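\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\re}{Re}

\title{The Steklov Spectrum: Recovery of a Generic Planar Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
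We consider the problem of recovering a planar domain from its Steklov eigenvalues. Earlier work has shown that the disc can be recovered, and that isospectral families of smooth simply connected domains are compact.

We prove that a generic smooth simply connected domain, in the sense of Baire, is determined up to congruence among all smooth bounded planar domains. This remains true if finitely many eigenvalues are discarded. More generally, a generic metric in any conformal class on an orientable surface with connected boundary is determined up to a conformal map which is an isometry on the boundary. For such a metric the spectrum determines the genus.

The proof treats the question as an orbit recovery problem for $O(2)$. High eigenvalues determine each diagonal of the Fourier matrix of the Dirichlet-to-Neumann operator up to a phase and a complex conjugation. We synchronize these choices by the method which Edidin and Katz used for the reflection-invariant bispectrum.
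\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the Steklov eigenvalue problem
\begin{equation}\label{eq.steklov}
\Delta U=0 \ \text{ in }\Omega,\qquad \partial_\nu U=\sigma U\ \text{ on }\partial\Omega,
\end{equation}
where
\begin{itemize}
\item $\Omega\subset\R^2$ is an unknown bounded connected domain with smooth boundary;
\item $\partial_\nu$ is the outward normal derivative.
\end{itemize}
The eigenvalues $0=\sigma_0<\sigma_1\le\sigma_2\le\cdots$ are those of the Dirichlet-to-Neumann operator $U|_{\partial\Omega}\mapsto\partial_\nu U$. The task is to recover $\Omega$ from them, up to congruence.

This analogue of Kac's question about drums goes back to Edward \cite{Ed1,Ed2} and is among the main problems discussed in the surveys \cite{GP,CGGS}. The disc is determined by its spectrum \cite{Wei,Ed1,GPPS}. Girouard, Parnovski, Polterovich and Sher \cite{GPPS} showed that the spectrum gives the number and lengths of the boundary components. Jollivet and Sharafutdinov studied the uniqueness problem for simply connected domains in \cite{JS1}. Using the zeta invariants of \cite{MS}, they proved that isospectral families are compact in the $C^\infty$ topology \cite{JS2}, which strengthened a theorem of \cite{Ed2}. In the other direction, isospectral surfaces were constructed in \cite{GHW}.

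When the boundary has corners, much of its geometry appears in the eigenvalue asymptotics \cite{KLPPS}. For smooth domains this source of information is missing. If $\Omega$ is simply connected with perimeter $2\pi$, then
\[
\sigma_{2m-1},\ \sigma_{2m}=m+O(m^{-\infty}),
\]
whatever its shape \cite{Roz,Ed1}. We know of no earlier theorem giving uniqueness, or even finiteness, for a dense set of smooth domains. Our main result, Theorem~\ref{thm.main}, has the following consequence.

\begin{corollary}\label{cor.planar}
Let $\mathcal U$ be the space of holomorphic maps on the unit disc $\mathbb D$ which extend to smooth embeddings of $\overline{\mathbb D}$ in $\C$, with the $C^\infty$ topology. There is a dense $G_\delta$ set of $\Phi\in\mathcal U$ for which $\Omega=\Phi(\mathbb D)$ has the following property. If $\tilde\Omega$ is a bounded connected planar domain with smooth boundary, and $\sigma_k(\tilde\Omega)=\sigma_k(\Omega)$ for all sufficiently large $k$, then $\tilde\Omega$ is congruent to $\Omega$.
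\end{corollary}

\begin{remark}
The domain $\tilde\Omega$ need not be generic or close to $\Omega$. Neither domain is assumed to be convex, symmetric or analytic. The corollary settles the generic form of the problem for simply connected domains. It makes no claim about exceptional domains.
\end{remark}

The idea which completes the proof comes from signal processing. Edidin and Katz \cite{EK} showed that a generic band-limited function on the circle is determined up to $O(2)$ by its invariants of degree at most three, apart from one small bandwidth. These invariants give only the real parts of triple products of Fourier coefficients, so each product is known up to its own complex conjugation. They observed that linear relations among the phases force all of these conjugations to agree.

Our unknown is an operator on the circle, which is also defined only up to $O(2)$, and the eigenvalues again give only real parts. Once these real parts have been extracted from the spectrum, the same mechanism recovers the orbit.

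\section{Statement of results}
\subsection{Operators on the circle}
Let $S=\R/2\pi\Z$ with the measure $ds/2\pi$. Write $\iota=\sqrt{-1}$, $e_j(s)=e^{\iota js}$, $D=-\iota\, d/ds$ and $\langle j\rangle=1+|j|$. Inner products are linear in the first variable. The Fourier matrix of an operator $K$ is $K(i,j)=\ip{Ke_j}{e_i}$. Let $\Diff$ be the space of smooth orientation preserving diffeomorphisms of $S$, with the $C^\infty$ topology. A property is \emph{generic} if it holds on a countable intersection of dense open sets.

\begin{definition}
A \emph{model} is an operator $K_*$ with real symmetric kernel such that, for some $B\geq 1$,
\begin{equation}\label{eq.model}
|K_*(i,j)|\le B e^{-(|i|+|j|)/B}.
\end{equation}
A \emph{pair} $(K_*,\varphi)$ consists of a model and an element $\varphi\in\Diff$. Its operator $\Lambda_\varphi$ is defined by
\begin{equation}\label{eq.pullback}
\ip{\Lambda_\varphi f}{f}=\ip{(|D|+K_*)(f\circ\varphi^{-1})}{f\circ\varphi^{-1}}.
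\end{equation}
\end{definition}

On functions of mean zero, $|D|^{-1}$ has kernel $-2\log|2\sin\frac{s-t}{2}|$. Changing variables in $\ip{|D|f}{f}=\ip{|D|^{-1}f'}{f'}$ shows that $\Lambda_\varphi=|D|+K_\varphi$, where $K_\varphi$ has the smooth real symmetric kernel
\begin{equation}\label{eq.kernel}
\varphi'(s)\varphi'(t)\,\kappa_*(\varphi(s),\varphi(t))
-2\,\partial_s\partial_t\log\frac{\sin\frac{\varphi(s)-\varphi(t)}2}{\sin\frac{s-t}2}.
\end{equation}
Here $\kappa_*$ is the kernel of $K_*$. Thus $\Lambda_\varphi$ has discrete spectrum $\sigma_0\le\sigma_1\le\cdots$. We call two pairs, or two surfaces, \emph{eventually isospectral} if their eigenvalues $\sigma_k$ agree for all large $k$. Objects attached to a second pair carry a tilde.

The group $O(2)$ acts on $S$, and hence on operators by conjugation. It fixes $|D|$. A rotation multiplies $K(i,j)$ by $\lambda^{i-j}$, where $|\lambda|=1$. If $K$ has a real kernel, the reflection $s\mapsto -s$ replaces $K(i,j)$ by $K(-i,-j)=\overline{K(i,j)}$.

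\begin{theorem}\label{thm.main}
Fix a model $K_*$. For generic $\varphi\in\Diff$, if a pair $(\tilde K_*,\tilde\varphi)$ is eventually isospectral to $(K_*,\varphi)$, then $\tilde\Lambda_{\tilde\varphi}$ lies in the $O(2)$-orbit of $\Lambda_\varphi$.
\end{theorem}

\subsection{Surfaces and planar domains}
By a \emph{surface} we mean a smooth compact connected orientable Riemannian surface with non-empty boundary. Problem~\eqref{eq.steklov} makes sense on any surface. A \emph{$\sigma$-isometry} is a conformal diffeomorphism which restricts to an isometry of the boundaries. It preserves the Steklov spectrum.

\begin{corollary}\label{cor.surface}
Let $(\Sigma,g)$ be a surface with connected boundary. For generic $F\in C^\infty(\Sigma)$, every surface which is eventually isospectral to $(\Sigma,e^{2F}g)$ is $\sigma$-isometric to it.
\end{corollary}

We deduce both corollaries from Theorem~\ref{thm.main} and two published results.
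\begin{enumerate}
\item[(A)] \cite{GPPS} Suppose that the boundary components of a surface have lengths $2\pi/a_1,\dots,2\pi/a_q$. Then $\sigma_k$ differs by $O(k^{-\infty})$ from the corresponding term in the increasing rearrangement of the $q$ sequences $0,a_l,a_l,2a_l,2a_l,\dots$.
\item[(B)] \cite{LU} If an isometry between the boundaries of two surfaces intertwines their Dirichlet-to-Neumann operators, then it extends to a $\sigma$-isometry.
\end{enumerate}

\begin{proof}[Proof of Corollaries~\ref{cor.planar} and~\ref{cor.surface}]
We first attach a pair to any surface with connected boundary of length $2\pi$. A collar of the boundary is conformal to a flat cylinder $S\times[0,\ell]$, smoothly up to the boundary. Let $(\theta,t)$ be its coordinates. Write the Dirichlet energy of the harmonic extension of $f(\theta)$, divided by $2\pi$, as $\ip{(|D|+K_*)f}{f}$.

The harmonic extension $U_j$ of $e_j$ is bounded by $1$. The $i$-th Fourier mode of $U_j-e^{-|j|t}e_j$ vanishes at $t=0$ and is bounded by $2$ at $t=\ell$. Hence $|K_*(i,j)|\le 2|i|/\sinh(|i|\ell)$, read as $2/\ell$ when $i=0$. By symmetry the same bound holds with $j$ in place of $i$, so $K_*$ is a model. Let $\theta=\varphi(s)$, where $s$ is arclength. Since the energy is conformally invariant, $\Lambda_\varphi$ is the Dirichlet-to-Neumann operator.

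The same model serves for a whole conformal class. For $\Phi(\mathbb D)$ we may take $K_*=0$. The conclusion of Theorem~\ref{thm.main} is unaffected by moving the origin of $s$. By the Kuratowski--Ulam theorem it therefore holds for a generic boundary density $ds/d\theta$, after rescaling the length to $2\pi$.

The maps $F\mapsto F|_{\partial\Sigma}$ and $\Phi\mapsto\log|\Phi'|\big|_{\partial\mathbb D}$ are continuous and open. For the second, multiply $\Phi'$ by the exponential of a holomorphic function with prescribed real part on the circle. The conclusion of the theorem thus holds for generic $F$ and for generic $\Phi$.

Now let $\tilde\Sigma$ be eventually isospectral to such a surface, and rescale both by the same factor. Each large integer has exactly two eigenvalues near it, and there are no other large eigenvalues. By (A), each $a_l$ for $\tilde\Sigma$ is an integer. Looking at common multiples shows that $q=1$, and then $a_1=1$. So $\tilde\Sigma$ also defines a pair, and Theorem~\ref{thm.main} and (B) give a $\sigma$-isometry.

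For planar domains this map is, after a reflection, a biholomorphism $\Psi$ with $|\Psi'|=1$ on the boundary. The harmonic function $\log|\Psi'|$ then vanishes, so $\Psi$ is a rigid motion.
\end{proof}

\subsection{Outline of the proof}
The proof of Theorem~\ref{thm.main} has an algebraic step and an analytic step. The following definition connects them.

\begin{definition}
Let $K$ and $\tilde K$ have real symmetric kernels. We say that $\tilde K$ \emph{matches} $K$ if for every trigonometric polynomial $\zeta=\sum\zeta_je_j$ there is a $\tilde\zeta=\sum\tilde\zeta_je_j$ such that $|\tilde\zeta_j|=|\zeta_j|$ for all $j$ and
\begin{equation}\label{eq.match}
\ip{\tilde K(e_i\tilde\zeta)}{e_i\tilde\zeta}=\ip{K(e_i\zeta)}{e_i\zeta}\qquad\text{for all } i\in\Z.
\end{equation}
\end{definition}

In Section~\ref{sec.orbit} we show that, generically, an operator which matches $K_\varphi$ lies in its $O(2)$-orbit (Proposition~\ref{prop.orbit}). In Sections~\ref{sec.high} and~\ref{sec.probe} we show that, generically, eventual isospectrality implies matching (Proposition~\ref{prop.match}). These two propositions prove the theorem.

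For the analytic step we add to $\varphi$ a small oscillation of high frequency $A$, whose envelope is given by $\zeta$. The eigenvalues near $A/2$ record the moduli $|\zeta_j|$. The eigenvalues near $A+i$ record the right side of~\eqref{eq.match}. An isospectral pair might imitate the second effect with oscillations at other frequencies. We exclude this using the fact that the power at each frequency is non-negative. A Baire category argument transfers the conclusion from the perturbed diffeomorphisms to $\varphi$.

\section{Recovering the $O(2)$-orbit}\label{sec.orbit}
This section proves the following proposition.

\begin{proposition}\label{prop.orbit}
Fix a model. For generic $\varphi$, every operator which matches $K_\varphi$ lies in the $O(2)$-orbit of $K_\varphi$.
\end{proposition}

For an operator $K$ and $n\ge1$, let $k_n(i)=K(i+n,i)$ be its $n$-th diagonal. Define a real linear map
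\[
\mathcal L_n\colon\C\to\R^\Z,\qquad (\mathcal L_n\alpha)(i)=\re\big(\bar\alpha\, k_n(i)\big).
\]

\begin{lemma}\label{lem.star}
For generic $\varphi$ the operator $K=K_\varphi$ satisfies the following condition.

\smallskip\noindent
$(*)$ For all distinct $a,c\ge1$, the map $\C^3\to\R^\Z$ which sends $(\alpha,\beta,\gamma)$ to the sequence
\[
(\mathcal L_a\alpha)(i)+(\mathcal L_{a+c}\beta)(i)+(\mathcal L_c\gamma)(i+a)
\]
is injective.
\end{lemma}

We first deduce the proposition from the lemma.

\begin{proof}[Proof of Proposition~\ref{prop.orbit}]
Suppose that $K$ satisfies $(*)$ and that $\tilde K$ matches $K$. Taking $\zeta=1$ shows that the main diagonals agree. In what follows $\zeta_0=1$, and after multiplying $\tilde\zeta$ by a constant we may assume that $\tilde\zeta_0=1$.

Take $\zeta=1+\alpha e_n$ with $|\alpha|=1$. Then~\eqref{eq.match} says that $\mathcal L_n\alpha=\tilde{\mathcal L}_n\tilde\alpha$ for some $\tilde\alpha$ with $|\tilde\alpha|=1$. By $(*)$ the map $\mathcal L_n$ is injective. Hence $\tilde{\mathcal L}_n$ is injective with the same image, and $O_n=\tilde{\mathcal L}_n^{-1}\mathcal L_n$ maps the unit circle into itself. Thus $O_n\in O(2)$. On the unit circle we can write
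\[
O_n\alpha=\lambda_n\alpha^{\delta_n},\qquad |\lambda_n|=1,\quad\delta_n=\pm1.
\]
Equivalently, $\tilde k_n=\lambda_nk_n$ if $\delta_n=1$, and $\tilde k_n=\lambda_n\overline{k_n}$ if $\delta_n=-1$.

Each diagonal is now known up to its own phase and conjugation. Following \cite{EK}, we compare these choices through a relation among phases. Let $a\ne c$, let $|\alpha|=|\gamma|=1$, and take
\[
\zeta=1+\alpha e_a+\alpha\gamma e_{a+c},\qquad
\tilde\zeta=1+\tilde\alpha e_a+\tilde\alpha\tilde\gamma e_{a+c}.
\]
Equation~\eqref{eq.match} says that the map in $(*)$ takes the same value at
\[
(\alpha,\ \alpha\gamma,\ \gamma)\qquad\text{and}\qquad
\big(O_a^{-1}\tilde\alpha,\ O_{a+c}^{-1}(\tilde\alpha\tilde\gamma),\ O_c^{-1}\tilde\gamma\big).
\]
These triples are therefore equal, so $O_{a+c}(\alpha\gamma)=O_a(\alpha)O_c(\gamma)$. That is,
\[
\lambda_{a+c}(\alpha\gamma)^{\delta_{a+c}}=\lambda_a\lambda_c\,\alpha^{\delta_a}\gamma^{\delta_c}.
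\]
Since $\alpha$ and $\gamma$ are arbitrary, $\delta_a=\delta_c=\delta_{a+c}$ and $\lambda_{a+c}=\lambda_a\lambda_c$.

All the signs are thus equal, and $\lambda_{n+1}=\lambda_1\lambda_n$ for $n\ge2$. Also $\lambda_2\lambda_3=\lambda_5=\lambda_1^2\lambda_3$. Hence $\lambda_n=\lambda_1^n$ for all $n\geq1$. Both matrices are Hermitian, so $\tilde K$ is obtained from $K$ by a rotation and possibly a reflection.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem.star}]
Fix $a$ and $c$. Injectivity is an open condition, so it suffices to show that it is dense. In a given open subset of $\Diff$ choose $\varphi_1$ at which the map has maximal rank. Suppose that its kernel contains $(\alpha,\beta,\gamma)\neq0$. Choose a non-zero coordinate of this vector. Let $\omega$ be its phase and let $n\in\{a,a+c,c\}$ be the corresponding index.

For a large integer $A$ put
\[
\varphi=\varphi_1\circ h,\qquad h^{-1}=\id+2\eps\re(e_A+\omega e_{A+n}),\qquad\eps=A^{-N}.
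\]
Then $\varphi\to\varphi_1$ in $C^{N-1}$ as $A\to\infty$. Fix $N\geq 10$ so large that $\varphi$ eventually lies in the given open set. The rank at $\varphi$ is then eventually equal to the rank at $\varphi_1$. So the kernel at $\varphi$ contains vectors which converge to $(\alpha,\beta,\gamma)$.

Let $i,j=A/2+O(1)$ with $i>j$, and put $E_j=e_j\circ h^{-1}$. Let $\Pi_-$ be the projection to negative frequencies, so that $|D|=D+2|D|\Pi_-$. A change of variables gives $\ip{DE_j}{E_i}=\ip{De_j}{e_i}=0$. Therefore
\[
K_\varphi(i,j)=2\ip{|D|\Pi_-E_j}{\Pi_-E_i}+\ip{K_{\varphi_1}E_j}{E_i}.
\]
Expand $E_j$ to first order in $\eps$. The remainder is $O(\eps^2A^3)$ in $H^1$. The other terms have frequencies of modulus at least $A/3$, so the smoothing operator $K_{\varphi_1}$ sends them to $O(A^{-\infty})$. Moreover
\[
\Pi_-E_j=\iota j\eps\,(e_{j-A}+\bar\omega e_{j-A-n})+O(\eps^2A^3).
\]
It follows that $4\eps^{-2}A^{-3}K_\varphi(i,j)$ tends to $\omega$ if $i-j=n$, and to $0$ otherwise.

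Now evaluate the sequence in $(*)$ at $i=\lfloor A/2\rfloor$ on the kernel vectors above, and multiply by $4\eps^{-2}A^{-3}$. The three indices $a,a+c,c$ are distinct, so the limit is the modulus of the chosen coordinate. This is a contradiction.
\end{proof}

\section{High eigenvalues}\label{sec.high}
Write $\varphi=\id+u$ with $u$ periodic. For $r\ge100$ let $\cK(r,B)$ be the set of pairs which satisfy~\eqref{eq.model} together with
\[
\varphi'\ge1/B,\qquad|\hat u(n)|\le B|n|^{-r}\quad(n\ne0).
\]
In this section all constants, and the meaning of ``large'', depend only on the parameters of the classes involved. On $\cK(r,B)$ the functions $\varphi'$, $1/\varphi'$ and $(\varphi^{-1})'$ are bounded in $C^{\lceil r-3\rceil}$.

\subsection{Amplitudes}
Let $u_{>L}$ be the part of $u$ with frequencies of modulus greater than $L$. Put
\[
\varphi_{[L]}=\varphi-u_{>L},\qquad p_L=-\big(u_{>L}/\varphi'\big)'.
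\]
For large $L$ the map $\varphi_{[L]}$ is a diffeomorphism with derivative at least $1/(2B)$. We define the \emph{amplitude} and the \emph{power} at frequency $n\geq1$ by
\[
b(n)=\widehat{p_L}(n)\ \text{ with } L=n^{0.9},\qquad P(n)=|b(n)|^2.
\]
The next lemma shows that the choice of cutoff matters very little.

\begin{lemma}\label{lem.amp}
On $\cK(r,B)$ the following hold.
\begin{enumerate}
\item $|b(n)|\le Cn^{1-r}$.
\item If $m$ is large, $L=m^{0.9}$ and $n\ge m/2$, then $|\widehat{p_L}(n)-b(n)|\le Cm^{-1.7r}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The $n$-th coefficient of $u_{>L}/\varphi'$ is $\sum_j\widehat{(1/\varphi')}(j)\,\widehat{u_{>L}}(n-j)$. The terms with $|j|\le n/2$ contribute $O(n^{-r})$, and the others contribute $O(n^{3-r}L^{1-r})$. Taking $L=n^{0.9}$ proves (1).

For (2), let $L_1\le L_2$ be the numbers $m^{0.9}$ and $n^{0.9}$ in increasing order. Put $v=u_{>L_1}-u_{>L_2}$. We must bound the $n$-th coefficient of $(v/\varphi')'$. Replacing $\varphi$ by $\varphi_{[L_2]}$ changes this function by
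\[
O\big(\|v\|_{C^1}\|u_{>L_2}\|_{C^2}\big)=O(L_1^{5-2r})=O(m^{-1.7r}).
\]
Both $v$ and $\varphi_{[L_2]}'$ are bounded trigonometric polynomials of degree at most $L_2$. The $j$-th derivative of their quotient is thus $O(L_2^j)$ for each $j$. Since $L_2\le(2n)^{0.9}$, the $n$-th coefficient of the quotient is $O(n^{-\infty})$.
\end{proof}

\subsection{The second order formula}
For $n>m\geq1$ set
\[
w(m,n)=\frac1{2m-n}-\frac1n\quad(n\ne2m),\qquad w(m,2m)=\frac1{2m}.
\]
We also write
\[
f_m=\sum_{|j|\le m^{0.95}}\overline{b(m-j)}\,e_j,\qquad
\|f\|_-^2=\sum_j\langle j\rangle^{-4}|\hat f(j)|^2.
\]

\begin{proposition}\label{prop.formula}
For a pair in $\cK(r,B)$ and large $m$, there are exactly two eigenvalues in $(m-\frac12,m+\frac12)$. Write them as $m+y(m)\pm d(m)$. Then
\begin{align}
d(m)^2&=m^2P(2m)+O(m^{-2.5r}),\label{eq.gap}\\
y(m)&=m^2\sum_{n>m}w(m,n)P(n)+Z(m)+O(m^{-2.5r}),\label{eq.shift}
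\end{align}
where
\begin{equation}\label{eq.Z}
Z(m)=\ip{K_\varphi f_m}{f_m}+O\big(m^{-1}\|f_m\|_-^2\big).
\end{equation}
Moreover, for large $R$,
\begin{equation}\label{eq.Zsum}
\sum_{m\ge R}|Z(m)|\le C\sum_{n\ge R/2}P(n).
\end{equation}
\end{proposition}

\begin{proof}
Put $L=m^{0.9}$ and $M=m^{0.95}$.

\smallskip\noindent\textbf{Step I. Reduction to a small density.}
Changing variables in~\eqref{eq.pullback} shows that the eigenvalues of $\Lambda_\varphi$ are those of the problem
\[
\Lambda_{\varphi_{[L]}}f=\sigma(1+p)f,\qquad 1+p=(\varphi^{-1}\circ\varphi_{[L]})'.
\]
The function $p$ is real, has mean zero and is bounded in $C^{\lceil r-3\rceil}$. Taylor's formula gives $p=p_L+O(\|u_{>L}\|_{C^1}^2)$. Since $\|u_{>L}\|_{C^1}=O(L^{2-r})$, the number $\eta=m\|p\|_\infty$ satisfies $\eta^3=O(m^{-2.5r})$. By Lemma~\ref{lem.amp}, for $n\ge m/2$ we have
\begin{equation}\label{eq.replace}
|\hat p(n)-b(n)|\le Cm^{-1.7r},\qquad|\hat p(n)|+|b(n)|\le Cn^{3-r}.
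\end{equation}

By~\eqref{eq.kernel}, the kernel of $K_{\varphi_{[L]}}$ has $C^j$ norm $O(L^{j+2})$ for each $j$. Let $K_0$ be the compression of this operator to the frequencies $|j|\le M$. The two differ by $O(m^{-\infty})$ in norm, so we may replace $\Lambda_{\varphi_{[L]}}$ by $\Lambda_0=|D|+K_0$. The kernels of $K_\varphi$ and $K_{\varphi_{[L]}}$ are bounded in $C^{10}$ and differ by $O(m^{-1})$ in that norm. Hence
\begin{equation}\label{eq.entries}
|K_\varphi(i,j)|\le C\langle i\rangle^{-5}\langle j\rangle^{-5},\qquad
|(K_0-K_\varphi)(i,j)|\le Cm^{-1}\langle i\rangle^{-5}\langle j\rangle^{-5},
\end{equation}
where the second bound is for $|i|,|j|\le M$.

\smallskip\noindent\textbf{Step II. Perturbation theory.}
On the frequencies $|j|\le M$ the operator $\Lambda_0$ is at most $M+C\le m/2$. On the other frequencies it equals $|D|$. So $m$ is a double eigenvalue at distance $1$ from the rest of the spectrum. By the min-max principle, the problem $\Lambda_0f=\sigma(1+p)f$ has exactly two eigenvalues in $(m-\frac12,m+\frac12)$, and both are $m+O(\eta)$.

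Let $\Pi$ be the projection to the span of $e_m$ and $e_{-m}$. Let $G$ equal $(m-\Lambda_0)^{-1}$ on the orthogonal complement of this span, and zero on the span. For $\sigma=m+t$ with $t=O(\eta)$, the Schur complement of $\Lambda_0-\sigma(1+p)$ on the range of $\Pi$ is
\[
-t(1+\Pi p\Pi)-m\,\Pi p\Pi+m^2\,\Pi pGp\Pi+O(\eta^3).
\]
The number of its negative eigenvalues counts how many of our two eigenvalues lie below $\sigma$. Multiplying on both sides by $(1+\Pi p\Pi)^{-1/2}$, we find that the two values of $t$ are within $O(\eta^3)$ of the eigenvalues of the Hermitian matrix
\[
-m\,\Pi p\Pi+m(\Pi p\Pi)^2+m^2\,\Pi pGp\Pi.
\]
The matrix $\Pi p\Pi$ has zero diagonal and off-diagonal entries $\hat p(\pm2m)$. The two diagonal entries of $\Pi pGp\Pi$ are equal, because $p$ and $G$ are real. Therefore $d(m)=m|\hat p(2m)|+O(\eta^2)$ and
\begin{equation}\label{eq.raw}
y(m)=m|\hat p(2m)|^2+m^2\ip{G(pe_m)}{pe_m}+O(\eta^3).
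\end{equation}
Squaring the first formula and using~\eqref{eq.replace} gives~\eqref{eq.gap}.

\smallskip\noindent\textbf{Step III. Evaluation of the shift.}
Define $G_0$ in the same way as $G$, with $|D|$ in place of $\Lambda_0$. Then
\[
\ip{G_0(pe_m)}{pe_m}=-\sum_{n\ge1}\frac{|\hat p(n)|^2}{n}+\sum_{n\ge1,\ n\ne2m}\frac{|\hat p(n)|^2}{m-|m-n|}.
\]
The terms with $n\le m$ cancel. So with $G_0$ in place of $G$, the first two terms of~\eqref{eq.raw} add up to $m^2\sum_{n>m}w(m,n)|\hat p(n)|^2$.

The remaining operator
\[
G-G_0=G_0K_0G_0+G_0K_0GK_0G_0
\]
acts only on the frequencies $|j|\le M$. There $G$ has norm at most $2/m$, and $mG_0$ multiplies $e_j$ by $1+O(|j|/m)$. Let $f$ be the part of $pe_m$ with these frequencies, so that $\hat f(j)=\overline{\hat p(m-j)}$. By~\eqref{eq.entries},
\[
m^2\ip{(G-G_0)f}{f}=\ip{K_\varphi f}{f}+O\big(m^{-1}\|f\|_-^2\big).
\]
By~\eqref{eq.replace} we may replace $\hat p$ by $b$ throughout, at a cost of $O(m^{6-2.7r})$. This proves~\eqref{eq.shift} and~\eqref{eq.Z}. Finally, \eqref{eq.entries} gives $|Z(m)|\le C\|f_m\|_-^2$, and summing over $m$ gives~\eqref{eq.Zsum}.
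\end{proof}

\subsection{Positivity and regularity}
The weights $w(m,n)$ change sign, but suitable sums of them do not. For any function $\psi$ and $n/2<m<n$ we have
\begin{equation}\label{eq.pair}
m\psi(m)w(m,n)+(n-m)\psi(n-m)w(n-m,n)=\frac{2m(n-m)}{n}\cdot\frac{\psi(m)-\psi(n-m)}{2m-n}.
\end{equation}

\begin{example}
The two eigenvalues near $m$ contribute $4my(m)+2d(m)^2$ to the sum of $\sigma^2-m^2$, up to higher order terms. Taking $\psi(m)=m^2$ in~\eqref{eq.pair}, we find that near the disc the total coefficient of $P(n)$ is $4\sum_{m<n}m(n-m)=\frac23(n^3-n)$. This agrees with Edward's formula for the first zeta invariant \cite{Ed1}.
\end{example}

\begin{lemma}\label{lem.positive}
For large $R$ put $\psi_R(m)=\max(m-R,0)$ and $c_R(n)=\sum_{0<m<n}m\psi_R(m)w(m,n)$. Then $0\le c_R(n)\le Cn^2$ for all $n$, and $c_R(n)\ge n^2/C$ for $n\ge4R$.
\end{lemma}

\begin{proof}
The last quotient in~\eqref{eq.pair} lies in $[0,1]$. It equals $1$ when $n\ge4R$ and $m\le3n/4$. If $n$ is even, the unpaired term $m=n/2$ equals $\psi_R(n/2)/2$.
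\end{proof}

The next proposition is a quantitative form of the compactness in \cite{Ed2,JS2}, adapted to our classes of pairs.

\begin{proposition}\label{prop.regular}
Let $N\ge101$. Suppose that a pair in $\cK(100,B)$ has the same eigenvalues $\sigma_k$, for $k\ge B$, as some pair in $\cK(N,B)$. Then it belongs to $\cK(N-1,B')$, where $B'$ depends only on $N$ and $B$.
\end{proposition}

\begin{proof}
The two pairs have the same shifts $y(m)$ for large $m$. Applying~\eqref{eq.shift} and Lemma~\ref{lem.amp} to the more regular pair gives $y(m)=O(m^{5-2N})$.

Suppose that the other pair lies in a class with exponent $r$, where $100\le r\le N-1$. We show that $r$ can be replaced by $\min(N-1,1.25r)$. Finitely many such steps prove the proposition.

Put $T(R)=\sum_{n\ge R}n^2P(n)$. Multiply~\eqref{eq.shift} by $\psi_R(m)/m\le1$ and sum over $m$. Lemma~\ref{lem.positive} and~\eqref{eq.Zsum} give
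\[
T(4R)\le C\big(R^{6-2N}+R^{1-2.5r}\big)+CR^{-2}T(R/2).
\]
Since $T$ is bounded, $N$ iterations give $T(R)\le C(R^{6-2N}+R^{1-2.5r})$. In particular
\[
|b(n)|\le C\big(n^{2-N}+n^{-1.25r}\big).
\]

Now let $n$ be large, $L=n^{0.9}$ and $v=u_{>L}/\varphi'$. Then $\hat u(n)=\sum_j\widehat{\varphi'}(j)\hat v(n-j)$. If $|j|\le n/2$, then Lemma~\ref{lem.amp}(2) gives
\[
|\hat v(n-j)|=\frac{|\widehat{p_L}(n-j)|}{n-j}\le C\big(n^{1-N}+n^{-1.25r}\big).
\]
The other terms contribute $O(n^{2-r}L^{1-r})=O(n^{-1.25r})$. Hence $|\hat u(n)|\le C(n^{1-N}+n^{-1.25r})$, as required.
\end{proof}

\section{Isospectral operators match}\label{sec.probe}
We complete the proof of Theorem~\ref{thm.main} with the following proposition.

\begin{proposition}\label{prop.match}
Fix a model $K_*$. For generic $\varphi$, if $(\tilde K_*,\tilde\varphi)$ is eventually isospectral to $(K_*,\varphi)$, then $\tilde K_{\tilde\varphi}$ matches $K_\varphi$.
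\end{proposition}

\subsection{The category argument}
Let $B$ be a positive integer and let $\mathcal B$ be a closed ball in the space of Hilbert--Schmidt operators. Let $\mathcal F(B,\mathcal B)$ be the set of $\varphi\in\Diff$ for which there is a pair $(\tilde K_*,\tilde\varphi)\in\cK(100,B)$ with
\[
\tilde K_{\tilde\varphi}\in\mathcal B,\qquad\tilde\sigma_k=\sigma_k\quad(k\ge B).
\]
We call such a pair a \emph{partner} of $\varphi$.

\begin{lemma}\label{lem.closed}
The set $\mathcal F(B,\mathcal B)$ is closed.
\end{lemma}

\begin{proof}
Take a convergent sequence in this set. By Proposition~\ref{prop.regular}, the diffeomorphisms of the partners are bounded in every $C^j$. Their derivatives are at least $1/B$, and their models satisfy~\eqref{eq.model}. So a subsequence of the partners converges smoothly to a pair in $\cK(100,B)$. By~\eqref{eq.kernel} the operators $\tilde K_{\tilde\varphi}$ converge in Hilbert--Schmidt norm, and hence each eigenvalue converges. The limit pair is a partner of the limit diffeomorphism.
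\end{proof}

\begin{proposition}\label{prop.probe}
Suppose that $\varphi_1$ is an interior point of $\mathcal F(B,\mathcal B)$ and that $\varphi_1-\id$ is a trigonometric polynomial. Then for every trigonometric polynomial $\zeta$ there are $K^\flat\in\mathcal B$ and $\tilde\zeta$, with $|\tilde\zeta_j|=|\zeta_j|$ for all $j$, such that
\[
\ip{K^\flat(e_i\tilde\zeta)}{e_i\tilde\zeta}=\ip{K_{\varphi_1}(e_i\zeta)}{e_i\zeta}\qquad\text{for all }i\in\Z.
\]
\end{proposition}

Assuming this, we obtain Proposition~\ref{prop.match} by the argument of Fort's theorem on semicontinuous set-valued maps \cite{Fort}.

\begin{proof}[Proof of Proposition~\ref{prop.match}]
Let $\mathcal B$ range over the balls with rational radius and center in a countable dense set. The boundary of a closed set is nowhere dense. So by Lemma~\ref{lem.closed}, a generic $\varphi$ lies on the boundary of none of the countably many sets $\mathcal F(B,\mathcal B)$.

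Let $(\tilde K_*,\tilde\varphi)$ be eventually isospectral to $(K_*,\varphi)$, and fix $\zeta$. For large $B$ and every ball $\mathcal B$ containing $\tilde K_{\tilde\varphi}$ we have $\varphi\in\mathcal F(B,\mathcal B)$. Hence $\varphi$ is an interior point of this set. We can therefore apply Proposition~\ref{prop.probe} with $\mathcal B$ shrinking to $\tilde K_{\tilde\varphi}$ and with $\varphi_1$ tending to $\varphi$. The resulting polynomials $\tilde\zeta$ lie in a compact torus, and any limit point satisfies~\eqref{eq.match}.
\end{proof}

\subsection{The perturbation}
The rest of this section proves Proposition~\ref{prop.probe}. Fix $N\ge101$ so large that every element of $\Diff$ which is close enough to $\varphi_1$ in $C^N$ belongs to $\mathcal F(B,\mathcal B)$. For a large integer $A$ put $\eps=A^{-N}$ and
\[
\varphi=\varphi_1+\eps\,\varphi_1'\,q,\qquad -q'=2\re\sum_j\overline{\zeta_j}\,e_{A-j},\qquad\hat q(0)=0.
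\]
Then $\varphi\to\varphi_1$ in $C^N$ as $A\to\infty$, so $\varphi$ has a partner $(\tilde K_*,\tilde\varphi)$.

From now on constants are independent of $A$. The letter $c$ denotes an arbitrary fixed number in $(0,1]$, on which they may depend. The pairs $(K_*,\varphi)$ lie in one class with exponent $N$. By Proposition~\ref{prop.regular}, their partners lie in one class with exponent $N-1$.

Let $I=\{A-j:\zeta_j\ne0\}$. If $n\ge cA$ and $L=n^{0.9}\le A/2$, then $u_{>L}=\eps\varphi_1'q$, so $p_L=-\eps q'+O(\eps^2)$. For such $n$,
\begin{equation}\label{eq.trueb}
b(n)=\eps\,\overline{\zeta_{A-n}}+O(\eps^2).
\end{equation}
Using Lemma~\ref{lem.amp}(1) for the larger values of $n$, we obtain
\begin{equation}\label{eq.off}
\sum_{n\ge cA,\ n\notin I}n^2P(n)=O\big(A^4\eps^4+A^{(5-2N)/0.9}\big)=O(\eps^{2.1}).
\end{equation}

Put $x(n)=\tilde P(n)-P(n)$. The two pairs have the same high eigenvalues, so~\eqref{eq.gap} and~\eqref{eq.shift} give
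\begin{gather}
\sum_{n\ge cA,\ n\text{ even}}n^2|x(n)|=O(\eps^{2.1}),\label{eq.even}\\
m^2\sum_{n>m}w(m,n)x(n)=Z(m)-\tilde Z(m)+O\big(m^{-2.5(N-1)}\big)\qquad(m\ge cA).\label{eq.compare}
\end{gather}

\subsection{Recovering the moduli}
\begin{lemma}\label{lem.moduli}
Let $X(R)=\sum_{n\ge R}n^2|x(n)|$. Then $X(cA)\le C\eps^2$.
\end{lemma}

\begin{proof}
By~\eqref{eq.Zsum}, \eqref{eq.trueb} and~\eqref{eq.off}, for $R=cA/4$ we have
\begin{equation}\label{eq.ZZ}
\sum_{m\ge R}\big(|Z(m)|+|\tilde Z(m)|\big)\le C\eps^2+CA^{-2}X(R/2).
\end{equation}
We first claim that
\begin{equation}\label{eq.onI}
A^2|x(n_0)|\le C\eps^2+CA^{-1/2}X(A/8)\qquad(n_0\in I).
\end{equation}
For even $n_0$ this follows from~\eqref{eq.even}, so suppose that $n_0$ is odd. Put
\[
H(m)=\sum_{n\ge A/8,\ n\text{ odd}}\frac{x(n)}{2m-n},\qquad
\mu=\sum_{n\ge A/8}|x(n)|\le CA^{-2}X(A/8).
\]
For odd $n$ and $n'$, the sum $\sum_{m\in\Z}(2m-n)^{-1}(2m-n')^{-1}$ equals $\pi^2/4$ if $n=n'$, and vanishes otherwise. Hence $\|H\|_{\ell^2}\le C\mu$ and
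\begin{equation}\label{eq.invert}
x(n_0)=\frac4{\pi^2}\sum_{m\in\Z}\frac{H(m)}{2m-n_0}.
\end{equation}

Let $A/4\le m\le3A/4$. Then $H(m)$ differs from $\sum_{n>m}w(m,n)x(n)$ in three ways. The terms with $n\le m$ contribute $O(\mu/A)$. The parts $-1/n$ of the weights contribute $O(\mu/A)$. The terms with $n$ even contribute $O(\eps^{2.1}/A^2)$. So \eqref{eq.compare} and~\eqref{eq.ZZ} give
\[
|H(m)|\le\frac{C\mu}{A}+\frac{C}{A^2}\big(|Z(m)|+|\tilde Z(m)|+\eps^{2.1}\big),
\]
and these values of $m$ contribute $O(\mu A^{-1}\log A+\eps^2A^{-2})$ to~\eqref{eq.invert}. By the Cauchy--Schwarz inequality, the other values contribute $O(\mu A^{-1/2})$. This proves~\eqref{eq.onI}.

Next multiply~\eqref{eq.compare} by $\psi_R(m)/m$ and sum over $m$. By~\eqref{eq.ZZ},
\[
\sum_nc_R(n)x(n)\le C\eps^2+CA^{-2}X(R/2).
\]
Write $|x|=x+2x_-$, where $x_-$ is the negative part. Since $\tilde P\ge0$, we have $x_-\le P$. Thus $x_-$ is controlled by~\eqref{eq.off} outside $I$, and by~\eqref{eq.onI} on $I$. Also $c_R(n)=0$ for $n\le R$. Lemma~\ref{lem.positive} now gives
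\[
X(cA)\le C\sum_nc_R(n)|x(n)|\le C\eps^2+CA^{-1/2}X(cA/8).
\]
This holds for every fixed $c$. Lemma~\ref{lem.amp}(1) gives the initial bound $X(cA)\le CA^7\eps^2$, and fourteen iterations prove the lemma.
\end{proof}

\subsection{Recovering the quadratic forms}
\begin{proof}[Proof of Proposition~\ref{prop.probe}]
By Lemma~\ref{lem.moduli}, the sequence $A^2\eps^{-2}x(n)$, $n\ge A/2$, is bounded in $\ell^1$. Together with~\eqref{eq.trueb} and~\eqref{eq.off}, this shows that
\[
\eps^{-1}|\tilde b(A-j)|\to|\zeta_j|,\qquad\sum_{n\ge A/2,\ n\notin I}\tilde P(n)=o(\eps^2).
\]
Pass to a subsequence of the integers $A$ along which the following limits exist, for all $j$ and all odd $k$:
\[
\tilde\zeta_j=\lim\eps^{-1}\overline{\tilde b(A-j)},\qquad
K^\flat=\lim\tilde K_{\tilde\varphi},\qquad
\xi(k)=\lim A^2\eps^{-2}x(2A+k).
\]
By~\eqref{eq.entries} the second limit holds in Hilbert--Schmidt norm, so $K^\flat\in\mathcal B$. The sequence $\xi$ is summable. It is also non-negative, because $x(2A+k)\ge-P(2A+k)$ and~\eqref{eq.off} applies.

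Fix $i$ and take $m=A+i$. Then $\eps^{-1}f_m\to e_i\zeta$ and $\eps^{-1}\tilde f_m\to e_i\tilde\zeta$ in $L^2$. By~\eqref{eq.Z}, the right side of~\eqref{eq.compare}, divided by $\eps^2$, tends to
\[
Q(i)=\ip{K_{\varphi_1}(e_i\zeta)}{e_i\zeta}-\ip{K^\flat(e_i\tilde\zeta)}{e_i\tilde\zeta}.
\]
On the left side, the even terms disappear by~\eqref{eq.even}. For odd $n=2A+k$ the weight is $1/(2i-k)+O(1/A)$. Since $1/(2i-k)\to0$ as $|k|\to\infty$, the $\ell^1$ bound allows us to pass to the limit. We obtain
\begin{equation}\label{eq.hilbert}
\sum_{k\text{ odd}}\frac{\xi(k)}{2i-k}=Q(i)\qquad(i\in\Z).
\end{equation}

The left side is the convolution of an $\ell^1$ sequence with an $\ell^2$ sequence. For $0<|\theta|<\pi$ we have $\sum_{l\text{ odd}}e^{\iota l\theta}/l=\frac{\iota\pi}2\operatorname{sgn}\theta$. Hence~\eqref{eq.hilbert} implies that, for almost every $\theta\in(-\pi,\pi)$,
\[
\frac{\iota\pi}{2}\operatorname{sgn}(\theta)\sum_k\xi(k)e^{\iota k\theta}=\sum_iQ(i)e^{2\iota i\theta}.
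\]
By~\eqref{eq.entries} the sequence $Q$ is summable, so both series define continuous functions. Comparing the two one-sided limits at $\theta=0$ gives $\sum_k\xi(k)=0$. Since $\xi\ge0$, we conclude that $\xi=0$. Then~\eqref{eq.hilbert} gives $Q=0$, which is the assertion.
\end{proof}

\section{Open questions}
\subsection{Other notions of genericity}
Our argument uses perturbations which are far larger than the existing Fourier coefficients at the same frequencies. It does not produce an explicit spectrally determined domain, and it gives no stability estimate. We do not know whether Corollary~\ref{cor.planar} holds almost surely when $\log|\Phi'|$ is a smooth Gaussian field on the circle.

\subsection{Several boundary components}
With several components, the arithmetic progressions in (A) interlace and can come very close to one another, so Proposition~\ref{prop.formula} does not apply as stated. One must also recover the blocks of the Dirichlet-to-Neumann operator which couple different components. Is a generic multiply connected planar domain determined by its Steklov spectrum?

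\end{document}
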